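\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{mathtools,amssymb,mathrsfs}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Str}{Str}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Loc}{Loc}
\newcommand{\IT}{\mathbb{T}}
\newcommand{\IR}{\mathbb{R}}
\newcommand{\IP}{\mathbb{P}}
\newcommand{\IE}{\mathbb{E}}
\newcommand{\IAA}{\mathscr{A}}
\newcommand{\IKK}{\mathscr{K}}
\newcommand{\Id}{\mathrm{d}}
\newcommand{\cc}{\mathbf{c}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\pa}{/\!/}
\newcommand{\eps}{\varepsilon}
\allowdisplaybreaks

\title[Localization for all forms on loop spaces]{Duistermaat-Heckman localization for all equivariantly closed forms on loop spaces}
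\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Given a closed even-dimensional Riemannian spin manifold $X$, we construct the supersymmetric path integral on its loop space $LX$ as an improper Wiener integral. We prove that \emph{every} equivariantly closed differential form on $LX$ is integrable and satisfies the localization formula predicted by Atiyah, Bismut and Witten. No condition is imposed on the growth of the form, on its kernels or on its algebraic structure. So far the formula was known for Chen's iterated integrals. If a closed form extends continuously to H\"older loops and lies in $L^p$ for some $p>1$, then its ordinary, absolutely convergent Wiener integral localizes. On the Chen form of any finite chain, closed or not, our integral equals the differential graded JLO cocycle. The main tool is a sequence of equivariantly closed cutoff forms which have compact support in the continuous loop space and converge to $1$ in every $L^p$ with $p<\infty$.
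\end{abstract}

\maketitle

\section{Summary of the main results}

Let $X$ be a closed connected Riemannian spin manifold of dimension $d=2l$, let $\IT=\IR/\mathbb{Z}$ and $LX=C^\infty(\IT,X)$. The rotation of loops is generated by the vector field $K(\gamma)=\dot\gamma$, whose zero set is $X\subset LX$. The equivariant differential $\Id_K\coloneqq\Id-\iota_K$ acts on
\[
\widehat\Omega(LX)\coloneqq\prod_{k=0}^\infty\Omega^k(LX),
\]
the space of formal sums of smooth complex forms. With $\mathscr E$ the energy and $\varpi$ the canonical two-form of $LX$, Atiyah \cite{atiyah} (following Witten) and Bismut \cite{bismut} predicted that the theorem of Duistermaat-Heckman and Berline-Vergne \cite{dh,bv} persists on $LX$. After a suitable normalization, one should have
\begin{equation}\label{abw}
\int_{LX}\mathrm e^{-(\mathscr E+\varpi)/t}\wedge\theta=\Loc(\theta)\coloneqq(2\pi\sqrt{-1})^{-l}\int_X\hat A(X)\wedge\theta|_X\quad\text{whenever }\Id_K\theta=0 .
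\end{equation}
Here $\hat A(X)=\det^{1/2}\frac{R/2}{\sinh(R/2)}$, and the left hand side is a formal expression. The subject of this paper is the question:
\begin{center}
\emph{Does \eqref{abw} hold for every equivariantly closed form,\\ with the left hand side defined by integration over Brownian loops?}
\end{center}
We show that it does.

\subsection{Earlier Work}
G\"uneysu and Ludewig \cite{gl} ask to what extent a localization formula holds on $LX$. They prove one for the iterated integrals \cite{gjp} of entire chains over $\Omega(X)$; see also \cite{ly,bcg}. Their functional is defined on chains, as a differential graded version of the JLO cocycle \cite{jlo}. G\"uneysu and Miehe \cite{gm} represent this cocycle by iterated It\^o integrals and prove a stochastic refinement of its localization. Their integrand is again built from a chain.

On the other hand, Lott \cite{lott} and Hanisch-Ludewig \cite{hl2} give a formula for the top degree part of $\mathrm e^{-\varpi}\wedge\theta$. It leads to a Wiener integral, called $W_t$ below, for suitable forms on the \emph{continuous} loop space (cf.\ \cite{survey}). Forms which involve $\dot\gamma$ are not of this kind. The extension of $W_t$ to iterated integrals by Stratonovich integration agrees with the cocycle only on a subspace \cite{hl1}.

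For arbitrary forms there is a cohomological result: Jones and Petrack \cite{jp} prove that restriction to $X$ identifies the $\Id_K$-cohomology of the invariant part of $\widehat\Omega(LX)$ with the de Rham cohomology of $X$. A stochastic version is due to L\'eandre \cite{leandre}. To our knowledge, neither Stokes' theorem nor \eqref{abw} has been proved for a path integral of general forms.

\subsection{Localization of Arbitrary Forms}
Embed $X$ into a Euclidean space, and let $R_N$ be the operation of mollifying a loop and projecting it back to $X$, as in \cite{leandre}. This map commutes with rotations. However, it is defined only on loops which do not oscillate too fast, and a cutoff \emph{function} would destroy the equation $\Id_K\theta=0$. In Theorem \ref{cutoff} we construct cutoff \emph{forms} $\chi_N$ which are equivariantly closed, are supported in a compact subset of the domain of $R_N$, and tend to $1$ in every $L^p$ with $p<\infty$, faster than any power of $1/N$. For $0<t\le1$ and $\theta\in\widehat\Omega(LX)$ we put
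\[
I_t(\theta)\coloneqq\lim_{N\to\infty}W_t(\chi_N\wedge R_N^*\theta),
\]
and we call $\theta$ integrable if the limit exists. Our main result, Theorem \ref{main}, states that the following integrals exist and satisfy
\begin{align*}
I_t(\Id_K\theta)&=0&&\text{for every }\theta\in\widehat\Omega(LX),\\
I_t(\theta)&=\Loc(\theta)&&\text{for every }\theta\in\widehat\Omega(LX)\text{ with }\Id_K\theta=0 .
\end{align*}

\subsection{Identification of the Integral}
The functional $\Loc$ has these two properties tautologically, so it matters that $I_t$ really is the path integral. We prove this in two ways.
\begin{itemize}
\item \emph{Wiener integrals} (Theorem \ref{lebesgue}). For bounded continuous forms on H\"older loops, closed or not, one has $I_t=W_t$. Moreover, let $\theta$ be a closed form which is continuous on H\"older loops and lies in $L^p$, for one $p>1$ and one $t$. Then the absolutely convergent integral $W_t(\theta)$ equals $\Loc(\theta)$. No regularization appears in this statement, and every equivariant cohomology class has such a representative.
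\item \emph{Chen forms} (Theorem \ref{chen}). On the iterated integral of any finite chain, closed or not, $I_t$ equals the cocycle of \cite{gl,gm}. Thus the discrepancy found in \cite{hl1} disappears once the form itself is mollified.
\end{itemize}
We make no claim about the convergence of $I_t$ on other non-closed forms, such as iterated integrals of non-closed infinite chains. We use the local index theorem, and so we do not obtain a new proof of it.

The difficulty lies in the construction of $\chi_N$. Closed cutoffs are familiar in finite dimensions \cite{mq,paradan}. But a Thom form in the Fourier modes of size $M$ has degree proportional to $M$, and the obvious bound on its norm overwhelms the probability that these modes are large. We cut off the Fourier coefficients of a \emph{nonlinear} function which detects large oscillations. By the Erd\H os-Tur\'an inequality, the number of factors different from $1$ is then almost linear in the number of oscillations, while each oscillation is exponentially unlikely.

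\section{Basic Properties of the Fermionic Wiener Integral}

Throughout, $0<t\le1$. The constants $C,c>0$ may change from line to line and do not depend on $t$. We fix an isometric embedding $X\subset\IR^m$ with coordinates $x^1,\dots,x^m$, and put $L_cX=C(\IT,X)$. Let $\Sigma$ be the spinor bundle, $D$ the Dirac operator and $\cc$ the quantization map, with $\cc(v)^2=-|v|^2$. All commutators are graded. We set
\[
D_t=(t/2)^{1/2}D,\qquad H_t=D_t^2,\qquad \cc_t(\alpha)=(t/2)^{\deg(\alpha)/2}\cc(\alpha),
\]
so that
\begin{equation}\label{susy}
[D_t,f]=\cc_t(\Id f),\qquad[D_t,\cc_t(\Id f)]=[H_t,f],\qquad f\in C^\infty(X).
\end{equation}
Let $\mu$ be the volume measure and $\mathsf p(t,x,y)$ the kernel of $\mathrm e^{t\Delta/2}$. Let $\IP^x_t$ be the law of the Brownian loop at $x$ of duration $t$, reparametrized to $[0,1]$, and put $\IP_t=\mu(X)^{-1}\int\IP^x_t\,\Id\mu(x)$. The stochastic parallel transport along $\gamma$ is denoted by $\pa_\tau$ and the anti-development by $\mathsf b_\tau$. The estimates for these objects that we need are collected in Lemma \ref{bridge}.

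\subsection{Definition of $W_t$}
Consider the $k$-forms on $C(\IT,\IR^m)$ of the shape
\[
\xi_k=\sum_{a\in\{1,\dots,m\}^k}\int_{\IT^k}\Id x^{a_1}(\tau_1)\wedge\dots\wedge\Id x^{a_k}(\tau_k)\;\xi_a(\Id\tau),
\]
where the $\xi_a$ are complex measures and $\Id x^a(\tau)$ is evaluation of the $a$-th component at $\tau$. The kernel $(\xi_a)$ is unique if it is antisymmetric, and we then put $|\xi_k|=\sum_a|\xi_a|(\IT^k)$. For $\xi=\sum_k\xi_k$ and $\Lambda\ge1$ let
\[
|\xi|_\Lambda=\sum_k\Lambda^k|\xi_k|,\qquad|\xi|=|\xi|_1,\qquad\IAA=\{\xi\colon|\xi|<\infty\}.
\]
Antisymmetrization does not increase total variation, so $\IAA$ is a Banach algebra under $\wedge$. The norm of the Bochner space $L^p(\IP_t;\IAA)$ is denoted by $\|\cdot\|_{p,t}$.

For almost every loop, the path
\[
\psi^a(\tau)=\pa_\tau^{-1}\,\cc_t(\Id x^a)_{\gamma(\tau)}\,\pa_\tau\in\mathrm{End}(\Sigma_{\gamma(0)})
\]
is continuous. It has Clifford degree one and norm at most $(t/2)^{1/2}$. For $\tau\in[0,1)^k$ let $\Psi^a(\tau)$ be the average of
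\begin{equation}\label{ordered}
\sgn(\sigma)\,\psi^{a_{\sigma1}}(\tau_{\sigma1})\cdots\psi^{a_{\sigma k}}(\tau_{\sigma k})
\end{equation}
over the permutations $\sigma$ with $\tau_{\sigma1}\le\dots\le\tau_{\sigma k}$.

\begin{definition}
For $\xi\in\IAA$ and $\theta\in L^1(\IP_t;\IAA)$ put
\begin{align*}
q_t(\xi)&=\mathrm e^{-\frac t8\int_0^1\mathrm{scal}(\gamma(\tau))\Id\tau}\sum_k\sum_a\int_{\IT^k}\Str\big(\Psi^a(\tau)\pa_1^{-1}\big)\,\xi_a(\Id\tau),\\
W_t(\theta)&=\int_X\mathsf p(t,x,x)\,\IE^x_t\big[q_t(\theta(\gamma))\big]\,\Id\mu(x).
\end{align*}
\end{definition}

Up to normalization, this is the functional of \cite{lott,hl2,survey}. Since $\Psi^a(\tau)$ is antisymmetric, any kernel of $\xi$ may be used to compute $q_t(\xi)$.

\begin{remark}\label{ties}
Let $\tau\in\IT^k$, and let $u\in\IR^k$ have distinct entries. As $\eps\to0+$, the number $\Str(\Psi^a(\tau+\eps u)\pa_1^{-1})$ converges. Its limit is given by the single term \eqref{ordered} in which ties among the $\tau_i$ are broken according to the order of the $u_i$. For times equal to $0$, this follows from $\psi^a(1)\pa_1^{-1}=\pa_1^{-1}\psi^a(0)$ and the graded cyclicity of $\Str$.
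\end{remark}

The next estimate combines Patodi's cancellation with the size of the Brownian holonomy, as in \cite{hsu,gm}.

\begin{lemma}\label{bound}
For $p>1$ one has $|W_t(\theta)|\le C_p\|\theta\|_{p,t}$.
\end{lemma}

\begin{proof}
If $A\in\mathrm{End}(\Sigma_x)$ has Clifford degree $\le k$ and $g\in\mathrm{Spin}(T_xX)$, then
\begin{equation}\label{patodi}
|\Str(Ag)|\le C|A|\,|g-1|^{(d-k)_+/2}.
\end{equation}
Indeed, we may assume that $g$ is close to $1$. Then $g=\mathrm e^B$ with $B$ of Clifford degree two and $|B|\le C|g-1|$, and $\Str(AB^j)=0$ for $k+2j<d$. As $\mathsf p(t,x,x)\le Ct^{-l}$, it follows that
\[
\mathsf p(t,x,x)\,|q_t(\xi)|\le C\big(1+|\pa_1-1|/t\big)^l\,|\xi| .
\]
Now apply H\"older's inequality and Lemma \ref{bridge} c).
\end{proof}

\subsection{Correlation Functions}
For differential operators $A_1,\dots,A_n$ on $\Sigma$ of pure parity and $0\le\tau_1<\dots<\tau_n<1$, let
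\[
\langle A_1(\tau_1)\cdots A_n(\tau_n)\rangle=\Str\big(\mathrm e^{-\tau_1H_t}A_1\mathrm e^{-(\tau_2-\tau_1)H_t}\cdots A_n\mathrm e^{-(1-\tau_n)H_t}\big).
\]
We extend this to distinct times in any order by graded symmetry. The result is a rotation invariant function of $n$ distinct points of $\IT$. For each cyclic order it is smooth in $t$ and in the gaps between consecutive points, up to the boundary of the simplex of gaps. This is because one of the gaps is at least $1/n$, which gives a smoothing factor, while $s\mapsto\mathrm e^{-sH_t}$ is smooth for $s\ge0$ on smooth sections. Away from collisions, $\partial/\partial\tau_j$ replaces $A_j$ by $[A_j,H_t]$. Since $\Str$ vanishes on commutators with $D_t$,
\begin{equation}\label{ward}
\sum_j\epsilon_j\big\langle A_1(\tau_1)\cdots[D_t,A_j](\tau_j)\cdots A_n(\tau_n)\big\rangle=0,\qquad\epsilon_j=(-1)^{|A_1|+\dots+|A_{j-1}|}.
\end{equation}

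A \emph{letter} is a function $f\in C^\infty(X)$ or one of the differentials $\Id x^a$. We write $f(\tau)$ for $f(\gamma(\tau))$. For letters $\alpha_j$, distinct times $\tau_j$ and $A_j=\cc_t(\alpha_j)$, the formulae of Lichnerowicz and Feynman-Kac together with the Markov property give
\begin{equation}\label{fk}
W_t\big(\alpha_1(\tau_1)\wedge\dots\wedge\alpha_n(\tau_n)\big)=\langle A_1(\tau_1)\cdots A_n(\tau_n)\rangle .
\end{equation}

Define $J_t$ in the same way as $W_t$, but replace each product $\psi_1\cdots\psi_k$ in \eqref{ordered}, taken at times $s_1\le\dots\le s_k$, by
\[
t^{-1}\sum_{i=0}^k(-1)^i\,\psi_1\cdots\psi_i\;\cc_t(\mathsf b_{s_{i+1}}-\mathsf b_{s_i})\;\psi_{i+1}\cdots\psi_k,\qquad s_0=0,\ s_{k+1}=1 .
\]
As $(k+1)2^{-k/2}$ is bounded, Lemma \ref{bridge} b) gives
\begin{equation}\label{jbound}
|J_t(\theta)|\le Ct^{-l-1}\|\theta\|_{2,t}.
\end{equation}
We use the Feynman-Kac formula for first order insertions (\cite[Theorem 3.2]{gm} with $n=1$ and $P_1=D$, which rests on \cite{bg}). It states that the kernel of $\int_0^T\mathrm e^{-sD^2/2}D\,\mathrm e^{-(T-s)D^2/2}\Id s$ at $(x,y)$ is
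\[
\mathsf p(T,x,y)\,\IE\big[\mathrm e^{-\frac18\int_0^T\mathrm{scal}}\,\cc(\mathsf b_T)\,\pa_T^{-1}\big],
\]
the expectation being over the Brownian bridge from $x$ to $y$ on $[0,T]$. Applied between consecutive times, it yields
\begin{equation}\label{fkj}
J_t\big(\alpha_1(\tau_1)\wedge\dots\wedge\alpha_n(\tau_n)\big)=\int_0^1\langle D_t(s)A_1(\tau_1)\cdots A_n(\tau_n)\rangle\,\Id s .
\end{equation}

\subsection{Cylinder Forms}
Let $V_M$ be the space of $\IR^m$-valued trigonometric polynomials of degree $\le M$, and let $\Pi_M$ be the Fourier projection onto it. A \emph{cylinder form} is a form $\Pi_M^*\zeta$ on $C(\IT,\IR^m)$, with $\zeta$ a smooth form on some $V_M$. We set $\Id_K\Pi_M^*\zeta=\Pi_M^*\Id_K\zeta$. Since $\Pi_M(L_cX)$ is bounded, a cylinder form defines a bounded Lipschitz map $L_cX\to\IAA$ of finite degree.

The following calculation is modelled on the closedness and the transgression of the JLO cocycle \cite{jlo,gs}.

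\begin{proposition}\label{cyl}
For every cylinder form $\theta$ and $0<t'<t\le1$,
\[
W_t(\Id_K\theta)=0,\qquad W_t(\theta)-W_{t'}(\theta)=-\int_{t'}^tJ_r(\Id_K\theta)\,\frac{\Id r}{2r},\qquad\lim_{t\to0+}W_t(\theta)=\Loc(\theta).
\]
\end{proposition}

\begin{proof}
Step 1: The first two identities hold.

Proof of Step 1: Polynomial forms are $C^1$-dense on balls of $V_M$. By Lemma \ref{bound} and \eqref{jbound} we may therefore assume
\[
\theta=\alpha_1(\varphi_1)\wedge\dots\wedge\alpha_n(\varphi_n),\qquad\alpha(\varphi)\coloneqq\int_\IT\varphi(\tau)\alpha(\tau)\,\Id\tau,
\]
where $\varphi_j\in C^\infty(\IT)$ and each $\alpha_j$ is some $x^a$ or $\Id x^a$. Let $k=\deg\theta$ and $A_j=\cc_t(\alpha_j)$. We have
\[
\Id_Kx^a(\varphi)=\Id x^a(\varphi),\qquad\Id_K\,\Id x^a(\varphi)=x^a(\varphi').
\]
The operator $x^a$ commutes with all the $A_i$, so the correlation function is continuous in its time variable. Integration by parts therefore turns $x^a(\varphi')$ into the insertion of $[H_t,x^a]$, smeared with $\varphi$. By \eqref{susy} and \eqref{fk}, $W_t(\Id_K\theta)$ is the left hand side of \eqref{ward} smeared with $\varphi_1\otimes\dots\otimes\varphi_n$. Thus it vanishes.

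In \eqref{fkj}, the same integration by parts meets one jump. It occurs when the time of $x^a$ increases past $s$, and it inserts $[D_t,x^a]=\cc_t(\Id x^a)$ in place of $D_t$ and $x^a$. Moving this operator to the $j$-th position cancels the Leibniz sign $\epsilon_j$. So each of the $k$ differentials contributes $-W_t(\theta)$. The remaining terms are evaluated by \eqref{ward} for the operators $D_t,A_1,\dots,A_n$, using $[D_t,D_t]=2H_t$. With the smearing understood, we get
\[
J_t(\Id_K\theta)=2\int_0^1\langle H_t(s)A_1(\tau_1)\cdots A_n(\tau_n)\rangle\,\Id s-k\,W_t(\theta).
\]
Differentiating \eqref{fk} shows that the right hand side is $-2t\,\partial_tW_t(\theta)$.

Step 2: The third identity holds.

Proof of Step 2: Let $x=\gamma(0)$. By Lemma \ref{bound} and Lemma \ref{bridge} b), replacing $\theta(\gamma)$ by its value at the constant loop $x$ changes $W_t(\theta)$ by $O(\sqrt t)$. Next, $\psi^a(\tau)-\psi^a(0)$ has Clifford degree one, and the supremum of its norm is $O(t)$ in every $L^p$. By \eqref{patodi}, replacing each $\psi^a(\tau)$ by $\psi^a(0)$ costs $O(\sqrt t)$. After this replacement, \eqref{ordered} differs from $\cc_t(\Id x^{a_1}\wedge\dots\wedge\Id x^{a_k})$ by an element of Clifford degree $\le k-2$ and norm $O(t^{k/2})$. By \eqref{patodi} this element contributes $O(t)$. Hence
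\[
W_t(\theta)=\Str\big(\cc_t(\theta|_X)\,\mathrm e^{-H_t}\big)+O(\sqrt t).
\]
Getzler's form of the local index theorem \cite[Theorem 4.1 and Proposition 3.21]{bgv} gives
\[
\lim_{t\to0+}\Str(\cc_t(\alpha)\mathrm e^{-H_t})=(2\pi\sqrt{-1})^{-l}\int_X\hat A(X)\wedge\alpha\quad\text{for all }\alpha\in\Omega(X).\qedhere
\]
\end{proof}

\section{Equivariantly Closed Cutoff Forms}

From now on $M,N,N'$ are powers of two. We fix
\begin{itemize}
\item $\kappa\in(0,1/2)$, the number $\eta\coloneqq1-2\kappa$, and an integer $Q\ge8/\eta$,
\item a smooth function $F\colon\IR\to[0,1]$ with $F=1$ on $(-\infty,1]$ and $F=0$ on $[4,\infty)$,
\item a Schwartz probability density $\varrho$ on $\IR$ with $\int\varrho(u)\mathrm e^{2\pi isu}\Id u=0$ for $|s|\ge1$.
\end{itemize}
The mollifier
\[
S_M\gamma(\tau)=\int_\IR\gamma(\tau+M^{-2}u)\,\varrho(u)\,\Id u
\]
commutes with rotations, factors through $\Pi_{M^2}$ and takes values in $V_{M^2}$. Let $y^a_M$ be the $a$-th component of $(\Pi_M-\Pi_{M/2})\gamma$, and put
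\[
\IKK_N=\big\{\gamma\in L_cX\colon\|y^a_M\|_\infty\le4M^{-\kappa}\text{ for all }M>N\text{ and all }a\big\}.
\]

Given $M$ and $a$, abbreviate $y=y_M^a$ and $h=M^{-\kappa}$, and set
\[
v(\tau)=1-F\big(y(\tau)^2/h^2\big),\qquad z_n=\int_\IT v(\tau)\mathrm e^{-2\pi in\tau}\Id\tau,\qquad r_n=n^QM^{-4Q-10}.
\]
Thus $v\ge0$, with $v=0$ where $|y|\le h$ and $v=1$ where $|y|\ge2h$. Each $z_n$ is a smooth function on $V_M$. We define the even cylinder forms
\begin{align}\label{theta}
\vartheta_M^a&=\prod_{n=1}^{M^4}\Big(F(|z_n|^2/r_n^2)-\frac{F'(|z_n|^2/r_n^2)}{\pi n\,r_n^2}\;\Id\,\mathrm{Re}\,z_n\wedge\Id\,\mathrm{Im}\,z_n\Big),\\
\nonumber\chi_N^{N'}&=\prod_{N<M\le N'}\prod_{a=1}^m\vartheta_M^a .
\end{align}
Rotation by $s$ multiplies $z_n$ by $\mathrm e^{2\pi ins}$. Hence
\[
\iota_K(\Id\,\mathrm{Re}\,z_n\wedge\Id\,\mathrm{Im}\,z_n)=-\pi n\,\Id|z_n|^2,
\]
so every factor in \eqref{theta} is equivariantly closed, and $\Id_K\chi_N^{N'}=0$. The $n$-th factor equals $1$ if $|z_n|\le r_n$ and vanishes if $|z_n|\ge2r_n$.

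\begin{theorem}\label{cutoff}
The following statements hold for all large $N$.

\emph{a)} Let $\beta\in(\kappa,1)$. On every $C^\beta$-bounded set of loops, $\chi_N^{N'}$ is independent of $N'$ for large $N'$. We call this value $\chi_N=\chi_N^\infty$, and put $\chi_N=0$ on the null set of loops which lie in no such $C^\beta$. At constant loops, $\chi_N=1$.

\emph{b)} $\chi_N$ vanishes outside $\IKK_N$. The set $\IKK_N$ is compact in $L_cX$ and bounded in $C^\kappa$. One has $\|S_M\gamma-\gamma\|_\infty\le CM^{-\kappa}$ for $\gamma\in\IKK_N$ and $M\ge N$, with $C$ independent of $M$ and $N$.

\emph{c)} For every $p\in[1,\infty)$ there is an $N_p$ such that
\[
\|\chi_N^{N'}-1\|_{p,t}\le\exp(-N^{\eta/2}/t)\quad\text{for all }N_p\le N<N'\le\infty,\ 0<t\le1 .
\]
Moreover, $\sup_t\|\chi_N^{N'}-\chi_N\|_{p,t}\to0$ as $N'\to\infty$, for every $p\in[1,\infty)$.
\end{theorem}

We need two lemmas. Let $B$ be the number of intervals $[i/M,(i+1)/M)$, $0\le i<M$, on which $|y|$ exceeds $h$ somewhere. Since $X$ is bounded, $\|y'\|_\infty\le CM^2$ on $L_cX$.

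\begin{lemma}\label{det}
For large $M$ and all $\gamma\in L_cX$:

\emph{a)} If $\vartheta_M^a(\gamma)\ne0$, then $\|y\|_\infty\le4h$.

\emph{b)} One has $|\vartheta_M^a(\gamma)-1|\le1_{\{B\ge1\}}\exp(BM^{\eta/3})$.
\end{lemma}

\begin{proof}
If $B=0$, then $v=0$ and $\vartheta_M^a=1$. So we may assume that $B\ge1$ and $\vartheta_M^a(\gamma)\ne0$. Then $|z_n|\le2r_n$ for $1\le n\le M^4$.

The Erd\H os-Tur\'an inequality \cite[Chapter 1]{mont} states that, with an absolute constant $C_0$,
\[
|\nu(I)-\ell|\le C_0\Big(\frac1k+\sum_{n=1}^k\frac{|\hat\nu(n)|}n\Big)
\]
for every probability measure $\nu$ on $\IT$, every arc $I$ of length $\ell$ and every integer $k\ge1$. We apply it to $\nu=v\,\Id\tau/z_0$. If $v$ vanishes on an arc of length $\ell$, we obtain
\begin{equation}\label{gap}
z_0\le k\sum_{n=1}^k|z_n|\le2k^2r_k\quad\text{for all integers $k$ with }2C_0/\ell\le k\le M^4 .
\end{equation}
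This is trivially true for $z_0=0$ as well.

a) The real function $y$ has mean zero, so it has a zero. Hence $v$ vanishes on an arc of length $cM^{-3}$, and \eqref{gap} with $k=M^4$ gives $z_0\le2M^{-2}$. Suppose that $\|y\|_\infty>4h$. By Bernstein's inequality $\|y'\|_\infty\le2\pi M\|y\|_\infty$, we then have $|y|\ge2h$ on an arc of length $1/(2\pi M)$. So $z_0\ge1/(2\pi M)$, which is a contradiction for large $M$.

b) We claim that $v$ vanishes on an arc of length $1/(16\pi B)$. If $B<M/2$, the complement of the $B$ intervals has measure at least $1/2$ and at most $B$ components. If $B\ge M/2$, we use a zero of $y$ and the bound $\|y'\|_\infty\le8\pi Mh$, which follows from a). This proves the claim.

Thus \eqref{gap} holds with $k=C_1B$, where $C_1$ is an absolute integer. If the $n$-th factor in \eqref{theta} differs from $1$, then
\[
r_n<|z_n|\le z_0\le2k^2r_k,\quad\text{and therefore}\quad n\le2k^{1+2/Q}\le CBM^{\eta/4}.
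\]
Since $|\Id z_n|\le CM/h$ in $\IAA$, every factor has norm at most $M^C$. Hence
\[
|\vartheta_M^a(\gamma)|\le\exp(CBM^{\eta/4}\log M),
\]
which implies b) for large $M$.
\end{proof}

\begin{lemma}\label{prob}
For large $M$ and all $j\ge1$ one has
\[
\IP_t\{B\ge j\}\le C(2M^3)^j\exp(-cjM^\eta/t).
\]
\end{lemma}

\begin{proof}
Rounding $\tau$ down to a multiple of $M^{-3}$ changes $y(\tau)$ by at most $C/M\le h/2$. So if $B\ge j$, there are such multiples $\tau_1,\dots,\tau_j$ in distinct intervals $I_1,\dots,I_j$, and signs $s_1,\dots,s_j$, with
\[
L(y)\coloneqq\sum_{i=1}^js_i\,y(\tau_i)\ge jh/2 .
\]
There are at most $(2M^3)^j$ choices of these data. We fix one.

For every real trigonometric polynomial $y$ of degree $\le M$ we have
\[
y(\tau_i)^2\le M\int_{I_i}y^2+2\int_{I_i}|yy'|,\qquad\|y'\|_2\le2\pi M\|y\|_2 .
\]
Hence $|L(y)|\le C\sqrt{jM}\,\|y\|_2$. So $L(y^a_M)=\int w\gamma^a\,\Id\tau$ for a real $w$ with spectrum in $M/2<|n|\le M$ and $\|w\|_2\le C\sqrt{jM}$. The primitive $\phi$ of $w$ with mean zero satisfies $\|\phi\|_2^2\le Cj/M$, and $L(y^a_M)=-\int\phi\,\Id\gamma^a$. Lemma \ref{bridge} a) gives
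\[
\IP_t\{L(y_M^a)\ge jh/2\}\le C\exp(-cjh^2M/t),
\]
and $h^2M=M^\eta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cutoff}]
a) On a $C^\beta$-bounded set, the classical estimate for partial Fourier sums gives $\|y^a_M\|_\infty\le CM^{-\beta}\log M$. So $\vartheta^a_M=1$ for large $M$. At constant loops all the $y^a_M$ vanish.

b) The first claim is Lemma \ref{det} a). For $\gamma\in\IKK_N$, the dyadic series of $\gamma$ converges uniformly, and Bernstein's inequality gives
\[
|\gamma(\tau)-\gamma(\tau')|\le C_N|\tau-\tau'|+C\sum_{M>N}M^{-\kappa}\min(1,M|\tau-\tau'|)\le C_N'|\tau-\tau'|^\kappa .
\]
As $\IKK_N$ is closed, it is compact. For $M\ge N$ we have $\|\gamma-\Pi_M\gamma\|_\infty\le CM^{-\kappa}$. In particular $\|\Pi_M\gamma\|_\infty\le C$, and so
\[
\|S_M\gamma-\gamma\|_\infty\le2\|\gamma-\Pi_M\gamma\|_\infty+CM^{-2}\|(\Pi_M\gamma)'\|_\infty\le CM^{-\kappa}.
\]

c) Put $p_M=M^{\eta/3}$. For large $M$, uniformly in $t\le1$, the two lemmas give
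\[
\IE_t\big[|\vartheta_M^a-1|^{p_M}\big]\le C\sum_{j\ge1}(2M^3)^j\exp\big(jM^{2\eta/3}-cjM^\eta/t\big)\le\exp(-c'M^\eta/t).
\]
Let $N$ be so large that $\sum_{M>N}m/p_M\le1/p$. We expand $\prod(1+(\vartheta^a_M-1))$ and apply H\"older's inequality with the exponents $p_M$ to each term. This gives
\[
\|\chi_N^{N'}-1\|_{p,t}\le\prod_{M>N}\big(1+\exp(-c'M^{2\eta/3}/t)\big)^m-1\le\exp(-N^{\eta/2}/t)
\]
for large $N$. The case $N'=\infty$ follows from Fatou's lemma.

Each single factor is bounded on $L_cX$. So for any $N$, the norm $\|\chi_N^{N'}\|_{2p,t}$ is bounded uniformly in $N'$ and $t$. The last claim now follows from $\chi_N-\chi_N^{N'}=\chi_N^{N'}\wedge(\chi_{N'}-1)$.
\end{proof}

\section{Localization of Arbitrary Forms on Loop Spaces}

Choose $\delta>0$ such that the nearest point projection $\pr\colon U\to X$ is smooth on the open $2\delta$-neighbourhood $U$ of $X$. The set
\[
U_M=\{y\in V_{M^2}\colon y(\IT)\subset U\}
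\]
is a finite-dimensional $\IT$-manifold, and $\pr$ induces a smooth equivariant map $U_M\to LX$. So for any $\theta\in\widehat\Omega(LX)$, the form $\pr^*\theta$ is an ordinary smooth form on $U_M$. Put
\[
G_M=\{\gamma\in L_cX\colon\|S_M\gamma-\gamma\|_\infty\le\delta\}.
\]
On $G_M$ we define $R_M=\pr\circ S_M$ and $R_M^*\theta=S_M^*\pr^*\theta$.

The set $S_M(G_M)$ has compact closure in $U_M$. Choose $\phi_M\in C_c^\infty(U_M)$ equal to $1$ near this closure. Then $\theta_M\coloneqq S_M^*(\phi_M\,\pr^*\theta)$ is a cylinder form, and
\begin{equation}\label{ext}
\theta_M=R_M^*\theta\quad\text{and}\quad\Id_K\theta_M=R_M^*\Id_K\theta\quad\text{on }G_M,\qquad\theta_M|_X=\theta|_X .
\end{equation}
We fix $N_0\ge N_2$ so large that Theorem \ref{cutoff} applies and $\IKK_N\subset G_M$ for all $M\ge N\ge N_0$. For such $M$ and $N$, the form $\chi_N\wedge R_M^*\theta$, extended by zero, equals $\chi_N\wedge\theta_M$. It lies in $L^p(\IP_t;\IAA)$ for every $p<\infty$.

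\begin{definition}
For $\theta\in\widehat\Omega(LX)$ and $N\ge N_0$ put $I_{t,N}(\theta)=W_t(\chi_N\wedge R_N^*\theta)$. The form $\theta$ is \emph{integrable} if $I_t(\theta)=\lim_{N\to\infty}I_{t,N}(\theta)$ exists.
\end{definition}

\begin{theorem}\label{main}
Let $\theta\in\widehat\Omega(LX)$ be arbitrary, and let $0<t\le1$.

\emph{a)} One has $W_t(\chi_N\wedge R_M^*\Id_K\theta)=0$ for all $M\ge N\ge N_0$. In particular, $\Id_K\theta$ is integrable and $I_t(\Id_K\theta)=0$.

\emph{b)} If $\Id_K\theta=0$, then $W_t(\chi_N\wedge R_M^*\theta)=\Loc(\theta)$ for all $M\ge N\ge N_0$. In particular, $\theta$ is integrable and
\[
I_t(\theta)=(2\pi\sqrt{-1})^{-l}\int_X\hat A(X)\wedge\theta|_X .
\]

\emph{c)} Assume that $\|1_{G_N}R_N^*\theta\|_{p,t}$ grows at most polynomially in $N$, for some $p>1$. Then the cutoff form may be omitted, in the sense that $I_{t,N}(\theta)-W_t(1_{G_N}R_N^*\theta)\to0$.
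\end{theorem}

\begin{proof}
The cylinder form $\chi_N^{N'}\wedge\theta_M$ has the equivariant differential $\chi_N^{N'}\wedge\Id_K\theta_M$. By Theorem \ref{cutoff} and \eqref{ext},
\begin{equation}\label{conv}
\chi_N^{N'}\wedge\theta_M\to\chi_N\wedge R_M^*\theta,\qquad\Id_K(\chi_N^{N'}\wedge\theta_M)\to\chi_N\wedge R_M^*\Id_K\theta\qquad(N'\to\infty)
\end{equation}
in $\|\cdot\|_{2,r}$, uniformly in $0<r\le1$.

a) This follows from \eqref{conv}, Lemma \ref{bound} and the first identity of Proposition \ref{cyl}.

b) Now the second limit in \eqref{conv} is zero. By \eqref{jbound} and the second identity of Proposition \ref{cyl}, the number $W_t(\chi_N\wedge\theta_M)$ does not depend on $t$. On the other hand, $\theta_M$ is bounded, so Lemma \ref{bound} and Theorem \ref{cutoff} c) give
\[
W_t(\chi_N\wedge\theta_M)=W_t(\theta_M)+O\big(\exp(-N^{\eta/2}/t)\big)\quad\text{as }t\to0+ .
\]
By the third identity of Proposition \ref{cyl}, this tends to $\Loc(\theta_M)=\Loc(\theta)$.

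c) The difference is $W_t\big((\chi_N-1)\wedge1_{G_N}R_N^*\theta\big)$. Apply Lemma \ref{bound} with an exponent in $(1,p)$, H\"older's inequality and Theorem \ref{cutoff} c).
\end{proof}

Since there is no class of admissible forms to be preserved, the customary formal manipulations are now justified without further checks.

\begin{corollary}
Let $\Id_K\theta=0$.

\emph{a)} $I_t(\theta)$ does not depend on $t$, on the metric, or on the auxiliary choices made above.

\emph{b)} For every invariant one-form $\lambda$ on $LX$ one has $I_t(\mathrm e^{\Id_K\lambda}\wedge\theta)=I_t(\theta)$.

\emph{c)} If $\sigma$ is a closed two-form on $LX$ and $f$ is a smooth function with $\iota_K\sigma=\Id f$, then $I_t(\mathrm e^{f+\sigma})=\Loc(\mathrm e^{f+\sigma})$.

\emph{d)} If $\mathscr C$ is a component of $LX$ consisting of noncontractible loops, then $I_t(1_{\mathscr C}\theta)=0$.
\end{corollary}

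\begin{proof}
All the integrands are equivariantly closed, so Theorem \ref{main} b) applies. The form $\theta|_X$ is closed, the class of $\hat A(X)$ does not depend on the metric, and $\mathrm e^{\Id_K\lambda}|_X-1$ is exact.
\end{proof}

We now remove the regularization for forms which have an ordinary Wiener integral. Let $L_\beta X$ be the closure of $LX$ in the $C^\beta$-norm. It contains the $C^{\beta'}$-loops for $\beta'>\beta$, and so it has full measure if $\beta<1/2$.

\begin{definition}
A form $\theta\in\widehat\Omega(LX)$ is \emph{H\"older regular} if, for some $\beta\in(0,1/2)$, there is a map $\bar\theta\colon L_\beta X\to\IAA$ such that
\begin{itemize}
\item $\bar\theta$ is finite and continuous with respect to each norm $|\cdot|_\Lambda$,
\item for $\gamma\in LX$, the restriction of $\bar\theta(\gamma)$ to $T_\gamma LX$ is $\theta_\gamma$.
\end{itemize}
\end{definition}

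Let $T_\gamma$ be the pointwise orthogonal projection onto $\gamma^*TX$. The map $\gamma\mapsto T_\gamma^*\bar\theta(\gamma)$ is continuous, so it is determined by $\theta$. Moreover $q_t\circ T_\gamma^*=q_t$, because $\psi^a$ involves only the tangential part of $\Id x^a$. We may therefore write $W_t(\theta)$ for $W_t(\bar\theta)$.

\begin{theorem}\label{lebesgue}
\emph{a)} Let $\theta$ be H\"older regular, with $\|\bar\theta\|_{p,t}<\infty$ for some $p>1$ and some $t$. If $\Id_K\theta=0$, then $W_t(\theta)=\Loc(\theta)$. If $\theta\in\Id_K\widehat\Omega(LX)$, then $W_t(\theta)=0$.

\emph{b)} Let $\theta$ be H\"older regular, not necessarily closed, with $\bar\theta$ bounded in each norm $|\cdot|_\Lambda$. Then $\theta$ is integrable and $I_t(\theta)=W_t(\theta)$.

\emph{c)} Every equivariantly closed form is cohomologous to a H\"older regular closed form $\theta$ with $\|\bar\theta\|_{p,t}<\infty$ for all $p<\infty$ and all $t$.
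\end{theorem}

\begin{proof}
Step 1: For almost every $\gamma$, and every $\zeta\in\IAA$ with absolutely continuous kernels,
\[
q_t\big(\zeta\wedge(R_M^*\theta)(\gamma)\big)\to q_t\big(\zeta\wedge\bar\theta(\gamma)\big)\quad\text{as }M\to\infty .
\]

Proof of Step 1: We may assume $\gamma\in C^{\beta'}$ with $\beta'>\beta$. The loops $R_M\gamma$ are defined for large $M$, are bounded in $C^{\beta'}$ and tend to $\gamma$ uniformly. So they tend to $\gamma$ in $C^\beta$. Let $T_M$ be multiplication by the matrix function $\Id\pr(S_M\gamma(\tau))$, which tends to $T_\gamma$ uniformly. The map $S_M^*$ is a contraction of $\IAA$. Hence on $G_M$, with $\Lambda$ depending only on $\pr$,
\begin{equation}\label{pull}
(R_M^*\theta)(\gamma)=S_M^*T_M^*\bar\theta(R_M\gamma),\qquad|(R_M^*\theta)(\gamma)|\le|\bar\theta(R_M\gamma)|_\Lambda .
\end{equation}
Furthermore $T_M^*\bar\theta(R_M\gamma)\to\xi\coloneqq T_\gamma^*\bar\theta(\gamma)$ in $\IAA$, and $q_t(\zeta\wedge\xi)=q_t(\zeta\wedge\bar\theta(\gamma))$. So it suffices to show that $q_t(\zeta\wedge S_M^*\xi)\to q_t(\zeta\wedge\xi)$.

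The map $S_M^*$ shifts the time variables of $\xi$ by $M^{-2}u_i$ and averages over independent $u_i$ with density $\varrho$. These $u_i$ are in uniformly random order. Ties which involve a time variable of $\zeta$ form a null set. The claim follows from Remark \ref{ties} and dominated convergence.

Step 2: Statement a) holds.

Proof of Step 2: The statement does not involve $\kappa$, so we may choose $\kappa\in(\beta,1/2)$. Fix $N\ge N_0$. The set $\bigcup_{M\ge N}R_M(\IKK_N)$ is bounded in $C^\kappa$, and hence relatively compact in $L_\beta X$. By \eqref{pull}, the forms $R_M^*\theta$ are uniformly bounded on $\IKK_N$. Step 1 with $\zeta=\chi_N(\gamma)$ and dominated convergence give
\[
W_t(\chi_N\wedge\bar\theta)=\lim_{M\to\infty}W_t(\chi_N\wedge R_M^*\theta).
\]
By Theorem \ref{main}, the right hand side is $\Loc(\theta)$ in the first case and $0$ in the second. As $N\to\infty$, the left hand side tends to $W_t(\theta)$, by H\"older's inequality and Theorem \ref{cutoff} c).

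Step 3: Statements b) and c) hold.

Proof of Step 3: In b), the forms $1_{G_N}R_N^*\theta$ are uniformly bounded by \eqref{pull}. So the claim follows from Theorem \ref{main} c), Step 1 with $\zeta=1$, and dominated convergence.

For c), let $\Id_K\theta'=0$, take $\beta\in(\kappa,1/2)$ and put $\bar\theta=\chi_{N_0}\wedge\theta'_{N_0}$. By Theorem \ref{cutoff}, this is locally on $L_\beta X$ a cylinder form, and it lies in every $L^p$ with $p<\infty$. Its restriction $\theta$ to $LX$ is therefore smooth and H\"older regular. By \eqref{ext}, $\Id_K\theta=0$ and $\theta|_X=\theta'|_X$. Closed forms are invariant, as $\Id_K^2=-\mathscr L_K$. So $\theta$ and $\theta'$ are cohomologous by the theorem of Jones and Petrack \cite{jp}.
\end{proof}

\section{Application to the Differential Graded JLO Cocycle}

Let $\omega_j=(\omega_j',\omega_j'')$, $0\le j\le n$, be pairs of homogeneous forms on $X$. Write $\alpha(\tau)$ for the pullback of $\alpha\in\Omega(X)$ under $\gamma\mapsto\gamma(\tau)$, and let $\Delta_n=\{0\le\tau_1\le\dots\le\tau_n\le1\}$. The extended Chen form \cite{gjp} of this chain is
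\[
\rho(\omega_0,\dots,\omega_n)=\omega_0'(0)\wedge\int_{\Delta_n}\bigwedge_{j=1}^n\big(\iota_K\omega_j'(\tau_j)-\omega_j''(\tau_j)\big)\,\Id\tau .
\]
Define the operators
\begin{align*}
P(\omega_1)&=[D_t,\cc_t(\omega_1')]-\cc_t(\Id\omega_1')+\cc_t(\omega_1''),\\
P(\omega_1,\omega_2)&=(-1)^{\deg\omega_1'}\big(\cc_t(\omega_1'\wedge\omega_2')-\cc_t(\omega_1')\cc_t(\omega_2')\big).
\end{align*}
The Chern character \cite{gl} of the Fredholm module $(D_t,\cc_t)$, with signs as in \cite{gm}, is
\[
\mathrm{Ch}_t(\omega_0,\dots,\omega_n)=\sum_{(I_1,\dots,I_k)}(-1)^k\int_{\Delta_k}\big\langle\cc_t(\omega_0')(0)\,P(\omega_{I_1})(\tau_1)\cdots P(\omega_{I_k})(\tau_k)\big\rangle\,\Id\tau .
\]
The sum runs over the decompositions of $(1,\dots,n)$ into consecutive blocks of length one or two.

\begin{theorem}\label{chen}
The form $\rho(\omega_0,\dots,\omega_n)$ is integrable, and
\[
I_t\big(\rho(\omega_0,\dots,\omega_n)\big)=\mathrm{Ch}_t(\omega_0,\dots,\omega_n).
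\]
\end{theorem}

\begin{proof}
Put $\eps=N^{-2}$. For a letter $\alpha$ let $\alpha_\eps(\tau)=\int\alpha(\tau+\eps u)\varrho(u)\Id u$. Thus $x_\eps=S_N\gamma$, and
\[
\iota_K\Id x^a_\eps(\tau)=\dot x^a_\eps(\tau),\qquad|\Id x_\eps^a(\tau)|\le1,\qquad|\dot x^a_\eps(\tau)|\le C/\eps .
\]

Step 1: It suffices to prove the following. If all the $\omega_j',\omega_j''$ are products of letters, and $\Theta_\eps$ arises from $\rho(\omega_0,\dots,\omega_n)$ by mollifying each letter, then $W_t(\Theta_\eps)\to\mathrm{Ch}_t(\omega_0,\dots,\omega_n)$.

Proof of Step 1: For each $\alpha$ among the $\omega_j',\omega_j''$, choose a compactly supported form $\sum_Jf_J\,\Id x^J$ on $\IR^m$ which equals $\pr^*\alpha$ within distance $\delta$ of $X$. In the Chen form, replace $\alpha(\tau)$ by $\sum_Jf_J(x_\eps(\tau))\,\Id x_\eps^J(\tau)$. The result agrees with $R_N^*\rho$ on $G_N$, and its norm is $O(\eps^{-n})$ on all of $L_cX$. By Theorem \ref{cutoff} c), its $W_t$-integral is $I_{t,N}(\rho)+o(1)$.

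For $f=f_J$, Taylor's formula at $x$ can be written as
\[
f(y)=\sum_{|\nu|\le2n}f_\nu(x)\,y^\nu+O(|y-x|^{2n+1}),\qquad\sum_\nu f_\nu(x)\,x^\nu=f(x),
\]
with smooth functions $f_\nu$. Put $y=x_\eps(\tau)$ and $x=\gamma(\tau+\eps u)$, and integrate against $\varrho(u)\Id u$. Lemma \ref{bridge} a) gives
\[
f(x_\eps(\tau))=\sum_\nu(f_\nu)_\eps(\tau)\,x_\eps(\tau)^\nu+O(\eps^{n+1/2})\quad\text{in }L^2(\IP_t),
\]
uniformly in $\tau$. The error changes the integral by $O(\sqrt\eps)$. The main terms are products of mollified letters. Since $\mathrm{Ch}_t$ is multilinear, the claim follows.

Step 2: One has
\begin{equation}\label{blocks}
\lim_{\eps\to0}W_t(\Theta_\eps)=\sum_{(I_1,\dots,I_k)}\int_{\Delta_k}\big\langle Z_0(0)\,Z_{I_1}(\tau_1)\cdots Z_{I_k}(\tau_k)\big\rangle\,\Id\tau,
\end{equation}
with the sum as above and with operators $Z_0$, $Z_I$ that are defined in the proof.

Proof of Step 2: Expand $\Theta_\eps$ into products of letters. The letters coming from $\omega_j$ form the $j$-th \emph{cluster}. Each cluster contains at most one velocity $\dot x^a_\eps$, and cluster $0$ contains none. By \eqref{fk}, a velocity amounts to a distributional derivative of the correlation function.

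If all other insertions have order zero, then
\begin{multline}\label{contact}
\partial_{s_1}\cdots\partial_{s_r}\big\langle x^{a_1}(s_1)\cdots x^{a_r}(s_r)\cdots\big\rangle\\
=\sum_{\mathscr M}\prod_{\{i,j\}\in\mathscr M}\delta_0(s_i-s_j)\,\Big\langle\prod_{\{i,j\}\in\mathscr M}t(\Id x^{a_i},\Id x^{a_j})(s_i)\prod_{i\text{ unmatched}}[x^{a_i},H_t](s_i)\cdots\Big\rangle .
\end{multline}
Here $\mathscr M$ runs over the partial matchings of $\{1,\dots,r\}$, and $\delta_0$ is the Dirac measure on $\IT$. To see this, differentiate one variable at a time. The function $x^{a_j}$ commutes with all insertions of order zero. So jumps in $s_j$ occur only at insertions which have already been differentiated, and there the jump inserts $[[x^{a_i},H_t],x^{a_j}]=t(\Id x^{a_i},\Id x^{a_j})$.

We pair \eqref{contact} with the mollifiers and integrate over $\Delta_n$. A letter of cluster $j$ then sits at the time $\tau_j+\eps u$, where $\tau_0=0$ and the offsets $u$ of all letters are independent with density $\varrho$. Suppose that the velocities of the clusters $i<j$ are matched, and that their offsets are $u_i$ and $u_j$. We integrate out $\tau_j$, which sets $\tau_j=\tau_i+\eps(u_i-u_j)$ modulo $1$. After doing so for all matched pairs, we are left with an integral over the remaining $\tau$'s and the offsets. Its integrand is a uniformly bounded correlation function times the indicator function of $\Delta_n$.

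Almost everywhere, the remaining $\tau$'s are distinct and nonzero. At such a point, the indicator function vanishes for small $\eps$, unless every matched pair satisfies $j=i+1$ and $u_i\ge u_j$, and the remaining $\tau$'s increase. Dominated convergence now gives \eqref{blocks}, with the following operators.

For an unmatched cluster, $Z$ is the expected product of the operators of its letters, ordered by their offsets with Koszul signs. Here a velocity $\dot x^a$ stands for $[x^a,H_t]$. For a matched pair $(i,i+1)$, put $s=u_i-u_{i+1}$. Then $Z$ is the expectation of $1_{\{s>0\}}$ times the ordered product of both clusters. In this product the two velocities are replaced by their contraction $t(\Id x^a,\Id x^{a'})$, and the offsets of the second cluster are increased by $s$. In both cases we sum over the terms of the expansion.

Step 3: One has $Z_0=\cc_t(\omega_0')$ and $Z_{(j)}=-P(\omega_j)$.

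Proof of Step 3: In a single cluster the order is uniformly random. So the expectation is the graded symmetrization of the product. For a product of letters $\alpha$ without a velocity, this is $\cc_t(\alpha)$. Apply the graded derivation $[D_t,\cdot]$ to this identity and use \eqref{susy}. The function letters contribute $\cc_t(\Id\alpha)$. The differentials contribute the negative of the operator belonging to $\iota_K\alpha$. Hence that operator is $\cc_t(\Id\alpha)-[D_t,\cc_t(\alpha)]$, and the claim follows.

Step 4: One has $Z_{(j,j+1)}=-P(\omega_j,\omega_{j+1})$.

Proof of Step 4: Put $\alpha=\omega_j'$ and $\alpha'=\omega_{j+1}'$. Contracting the two velocities gives $t\sum_i\iota_{e_i}\alpha\otimes\iota_{e_i}\alpha'$, with $(e_i)$ an orthonormal frame. All the remaining operators act pointwise.

Wick's formula in the Clifford algebra expands an ordered product of factors $\cc_t(v_1),\cc_t(v_2),\dots$ with offsets $w_1,w_2,\dots$ as a signed sum over partial pairings. A pair $i<i'$ contributes $-\frac t2(v_i,v_{i'})\sgn(w_{i'}-w_i)$. The unpaired factors contribute $\cc_t$ of their wedge product. Given $s$, the offsets are independent, so the expectation factorizes over the pairs. The sign has mean $0$ for a pair within one cluster. For a pair joining the two clusters it has mean
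\[
g(s)=2\,\mathrm{Prob}\{u-u'<s\}-1,
\]
where $u,u'$ are independent with density $\varrho$. Now $s$ itself has the continuous symmetric law of $u-u'$. Hence $g(s)$ is uniformly distributed on $[-1,1]$, and almost surely $s>0$ if and only if $g(s)>0$.

Write $\cc_t(\alpha)\cc_t(\alpha')=\sum_{r\ge0}C_r(\alpha,\alpha')$, where $C_r$ collects the terms of Wick's formula with $r$ pairs joining $\alpha$ and $\alpha'$. Thus $C_0(\alpha,\alpha')=\cc_t(\alpha\wedge\alpha')$. Singling out one of the $r$ pairs gives
\[
\frac t2\sum_iC_{r-1}(\iota_{e_i}\alpha,\iota_{e_i}\alpha')=(-1)^{\deg\alpha}\,r\,C_r(\alpha,\alpha').
\]
Therefore
\begin{align*}
Z_{(j,j+1)}&=\frac t2\int_0^1\sum_{r\ge1}g^{r-1}\sum_iC_{r-1}(\iota_{e_i}\alpha,\iota_{e_i}\alpha')\,\Id g\\
&=(-1)^{\deg\alpha}\sum_{r\ge1}C_r(\alpha,\alpha')=-P(\omega_j,\omega_{j+1}).
\end{align*}
Inserting Steps 3 and 4 into \eqref{blocks} proves the theorem.
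\end{proof}

\begin{remark}
If only the velocities were mollified, then $g$ would be replaced by $1$ in Step 4, and $C_r$ would appear with the coefficient $r$. The correct coefficient arises because $R_N^*$ mollifies $\dot x$ and $\Id x$ with the same kernel, as it must in order to commute with $\iota_K$.
\end{remark}

\section{Appendix}

We derive the estimates for Brownian loops used above. They follow from the standard bounds (cf.\ \cite[Chapter 5]{hsu}), valid for $0<t\le1$,
\[
\mathsf p(t,x,y)\le Ct^{-l},\qquad\mathsf p(t,x,x)\ge ct^{-l},\qquad|\nabla_y\log\mathsf p(t,y,x)|\le C\Big(\frac{|x-y|}t+\frac1{\sqrt t}\Big).
\]
Let $\|\cdot\|_{L^p}$ denote the norm of $L^p(\IP^x_t)$, where $1\le p<\infty$. All constants are uniform in $x\in X$ and $0<t\le1$.

\begin{lemma}\label{bridge}
\emph{a)} For every piecewise $C^1$ function $\phi\colon[0,1]\to\IR$ with $\|\phi\|_2>0$ and every $r>0$,
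\[
\IP^x_t\Big\{\Big|\int_0^1\phi\,\Id\gamma^a\Big|\ge r\Big\}\le C\exp\Big(-\frac{cr^2}{t\|\phi\|_2^2}\Big).
\]
In particular $\|\gamma(\tau)-\gamma(\tau')\|_{L^p}\le C_p(t|\tau-\tau'|)^{1/2}$, and almost every loop lies in $C^\beta$ for all $\beta<1/2$.

\emph{b)} The suprema over $\tau\in[0,1]$ of $|\mathsf b_\tau|$, of $|\gamma(\tau)-x|$ and of $|\pa_\tau^{-1}\Id x^a_{\gamma(\tau)}-\Id x^a_x|$ have $L^p$-norm at most $C_p\sqrt t$.

\emph{c)} The holonomy in $\Sigma$ satisfies $\|\pa_1-1\|_{L^p}\le C_pt$.
\end{lemma}

\begin{proof}
a) By time reversal it suffices to treat the integral over $[0,1/2]$. On this interval, $\IP_t^x$ has the bounded density $\mathsf p(t/2,\gamma(1/2),x)/\mathsf p(t,x,x)$ with respect to the diffusion generated by $t\Delta/2$. Under that diffusion, the integral is the sum of a martingale with quadratic variation at most $t\|\phi\|_2^2$ and a term bounded by $Ct\|\phi\|_2$. The exponential martingale inequality gives the tail bound. For the remaining claims, take $\phi$ to be an indicator function and apply Kolmogorov's criterion.

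b) Under $\IP^x_t$ we have $\Id\mathsf b=\sqrt t\,\Id w+Y_\tau\Id\tau$, with a Euclidean Brownian motion $w$ and
\[
Y_\tau=t\,\pa_\tau^{-1}\nabla\log\mathsf p(t(1-\tau),\gamma(\tau),x).
\]
By a), $\|\gamma(\tau)-x\|_{L^p}\le C_p\sqrt{t(1-\tau)}$. So the gradient bound gives $\|Y_\tau\|_{L^p}\le C_p\sqrt{t/(1-\tau)}$, which proves the claim for $\mathsf b$. For a smooth section $\Phi$ of a bundle with metric connection, It\^o's formula reads
\begin{equation}\label{ito}
\pa_\tau^{-1}\Phi(\gamma(\tau))-\Phi(x)=\int_0^\tau\pa_s^{-1}\nabla_{\pa_s\Id\mathsf b_s}\Phi-\frac t2\int_0^\tau\pa_s^{-1}\nabla^\dagger\nabla\Phi\,\Id s .
\end{equation}
The other two claims follow from this formula with $\Phi=x^a$ and $\Phi=\Id x^a$, and from the Burkholder-Davis-Gundy inequality.

c) Extend a unit vector of $\Sigma_x$ by radial parallel transport and multiply it by a cutoff function. This gives a section $\Phi$ which is bounded in $C^2$ uniformly in $x$ and satisfies $|\nabla\Phi(y)|\le C|y-x|$. Take $\tau=1$ in \eqref{ito}. The martingale part and the last term are $O(t)$ in $L^p$. The drift part is bounded in $L^p$ by
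\[
C\int_0^1\|\gamma(s)-x\|_{L^{2p}}\,\|Y_s\|_{L^{2p}}\,\Id s\le C_pt .\qedhere
\]
\end{proof}

\end{document}
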